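# The sharp coefficient regularity for Wolff's theorem, and the dimension of elliptic measure in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a real, uniformly elliptic, not necessarily symmetric matrix. If $A$ has a square-Dini modulus of continuity, we prove that its elliptic measure in every planar domain is carried by a set of $\sigma$-finite length. The conclusion fails for every modulus that is not square-Dini. In every dimension we also prove that, for VMO coefficients, the Hausdorff dimension of elliptic measure obeys the optimal bound for harmonic measure. This answers a question of Guillén-Mola.

## 1. Introduction

Throughout, $A$ is a measurable real $n\times n$ matrix on $\mathbb R^n$, $n\ge2$, with
$$A(x)p\cdot p\ge \Lambda^{-1}|p|^2,\qquad |A(x)|\le\Lambda. \tag{1.1}$$
For a bounded domain $\Omega$, let $\omega=\omega_{\Omega,A}$ be the elliptic measure of $\operatorname{div}(A\nabla\,\cdot)$, with any fixed pole. No regularity of $\Omega$ is assumed. The dimension of a measure is the infimum of the Hausdorff dimensions of the sets that carry it.

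### Previous results

Jones and Wolff [JW] proved that planar harmonic measure has dimension at most 1. Wolff [W1] proved that it is carried by a set of $\sigma$-finite length. Sweezy [S] showed that both statements fail for general $A$. Guillén-Mola, Prats and Tolsa [GPT] asked which conditions on $A$ restore them. The best previous results in the plane are these.

* Wolff's conclusion holds if $A$ is Lipschitz and $\Omega$ is Reifenberg flat with small constant [GPT].
* It holds in every domain if $A$ is symmetric with constant determinant and is Hölder continuous. Hölder continuity may be replaced by certain Sobolev or Dini mean oscillation conditions (Guillén-Mola [G]). Such operators become the Laplacian after a change of variables that depends only on $A$.
* The weaker conclusion $\dim\omega\le1$ holds in every domain if $A$ is continuous, or if $A$ is symmetric, has constant determinant and is in VMO [G].

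In higher dimensions, put
$$d_n=\sup\{\dim\omega_{\Omega,I}:\ \Omega\subset\mathbb R^n\text{ a bounded domain}\}.$$
Bourgain [B] proved $d_n<n$, and Wolff [W2] showed that $d_3>2$. The recent preprints [P1, P2] give $d_n<n-\frac1{n-1}$ for $n\ge3$. Guillén-Mola [G, §1] asked whether $\dim\omega_{\Omega,A}\le d_n$ for every continuous $A$.

### New results

Define
$$\theta(\xi,r)=\operatorname*{ess\,sup}_{x,y\in B(\xi,r)}|A(x)-A(y)|,\qquad 
\mathcal D=\Big\{\xi:\int_0^1\theta(\xi,r)^2\,\frac{dr}r<\infty\Big\}.$$

**Theorem A.** *Let $\Omega\subset\mathbb R^2$ be any bounded domain and let $A$ satisfy (1.1). Then*
$$\limsup_{r\to0}\frac{\omega(B(\xi,r))}{r}>0\qquad\text{for }\omega\text{-a.e. }\xi\in\mathcal D .$$
*In particular, $\omega|_{\mathcal D}$ is carried by a set of $\sigma$-finite length.*

By a *modulus* we mean a continuous, concave, nondecreasing function $\vartheta$ on $[0,\infty)$ with $\vartheta(0)=0$.

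**Theorem B.** *Let $\vartheta$ be a modulus with $\int_0^1\vartheta(r)^2\,dr/r=\infty$. There are a quasidisc $\Omega$ and a symmetric uniformly elliptic $A$, with $\det A=1$ and $|A(x)-A(y)|\le\vartheta(|x-y|)$, such that $\omega_{\Omega,A}$ vanishes on every set of $\sigma$-finite length.*

Hence **Wolff's theorem holds for all planar domains and all uniformly elliptic matrices with modulus $\vartheta$ if and only if**
$$\int_0^1\vartheta(r)^2\,\frac{dr}{r}<\infty .$$
For $\vartheta(r)\approx(\log 1/r)^{-\gamma}$ the condition is $\gamma>1/2$. In general domains, Theorem A is new already for Lipschitz coefficients. Its proof does not use Wolff's theorem.

For the third theorem, let $\mathcal V$ be the set of points $\xi$ such that the mean oscillation of $A$ on $B(\xi,r)$ tends to $0$ as $r\to0$.

**Theorem C.** *Let $\Omega\subset\mathbb R^n$ be any bounded domain and let $A$ satisfy (1.1). Then $\omega|_{\mathcal V}$ is carried by a set of Hausdorff dimension at most $d_n$. In particular, $\dim\omega_{\Omega,A}\le d_n$ if $A$ is continuous or belongs to VMO.*

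Every dimension bound for harmonic measure therefore holds for these operators, whatever the ellipticity constant. Theorems A and C pass to unbounded domains by exhaustion.

### Method

For Theorem A we first spread out the elliptic measure by a penalized obstacle problem. We then replace $A$ by a matrix that, on the level set $\{w=t\}$ of the new solution $w$, is smooth at the much larger scale $t^{1/8}$. The relative entropy created by this replacement is quadratic in the change of coefficients, which explains the square in the hypothesis. Finally we bound the integral of $\log(1/|\nabla w|)$ using the total curvature of level curves.

Logarithmic gradient integrals are the central tool of [C, JW, W1, GPT]. Quadratic conditions on coefficients are familiar from the study of absolute continuity in regular domains [FJK, FKP]. Our entropy identity is an analogue of those for Fokker–Planck equations [BRS]. Theorem B combines quasiconformal push-forwards, as in [CFK, S], with complex Riesz products [Z, Ch. V]. Theorem C is a blow-up argument in the spirit of Furstenberg's microsets, with scales chosen as in Pliss's lemma.

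We freely use the De Giorgi–Nash–Moser and Schauder theories [GT, Chs. 6 and 8], and basic facts on capacity and Sobolev functions [HKM].

## 2. Subsolutions

A *subsolution* is a function $u\in W^{1,2}_{\rm loc}$ for which $\operatorname{div}(A\nabla u)$ is a positive measure, called its *Riesz measure*. This measure does not charge sets of capacity zero. Sobolev functions are identified with their precise representatives, which are defined quasi-everywhere (q.e.) as limits of averages.

Fix $0\le f_0\in C_c^\infty(\Omega)$ with integral 1. Let $u\in W_0^{1,2}(\Omega)$ solve $-\operatorname{div}(A^T\nabla u)=f_0$, and extend it by zero. Then $u$ is bounded and nonnegative, and $u=0$ q.e. outside $\Omega$. Put $\mu=\int\omega^xf_0(x)\,dx$. By Harnack's inequality, $C^{-1}\omega\le\mu\le C\omega$.

If $g\in C_c^\infty(\mathbb R^n)$ and $h\in g+W^{1,2}_0(\Omega)$ solves $\operatorname{div}(A\nabla h)=0$, then
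$$\int g\,d\mu-\int gf_0=\int f_0(h-g)=\int A^T\nabla u\cdot\nabla(h-g)=-\int A^T\nabla u\cdot\nabla g.$$
Thus
$$\operatorname{div}(A^T\nabla u)=\mu-f_0\ \text{ in }\mathbb R^n,\qquad u=0\quad\mu\text{-a.e.} \tag{2.1}$$
Our hypotheses are invariant under transposition. When using (2.1), we write $A$ in place of $A^T$.

**Lemma 1.** *Let $u\ge0$ be a subsolution in $B(\xi,8r)$ with Riesz measure $\mu$, and suppose $u(\xi)=0$. Then*
$$\operatorname*{ess\,sup}_{B(\xi,r)}u\le C\int_0^{8r}\mu(B(\xi,s))\,s^{1-n}\,ds.$$

*Proof.* Let $h$ be the solution in $B(\xi,2r)$ with the boundary values of $u$. Then $h-u$ is the Green potential of $\mu$. The Green function of this ball is at most $Ck(|x-y|)$, where $k(t)=\int_t^{8r}s^{1-n}ds$; see [GW] for $n\ge3$ and [DK] for $n=2$.

The function $k(|\cdot-y|)$ is superharmonic. Averaging over balls that shrink to $\xi$ therefore gives
$$h(\xi)\le C\int_{B(\xi,2r)}k(|\xi-y|)\,d\mu(y).$$
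Now use Fubini's theorem, $0\le u\le h$, and Harnack's inequality for $h$. ∎

The next lemma is a form of Kato's inequality.

**Lemma 2.** *Let $u\le v$ be subsolutions for the same matrix, with Riesz measures $\mu$ and $\nu$. If $u=v$ q.e. on a compact set $E$, then $\mu|_E\le\nu|_E$.*

*Proof.* Put $z=v-u$. For a test function $g\ge0$,
$$\int g\,(1-z/\varepsilon)_+\,d(\nu-\mu)=\frac1\varepsilon\int_{\{z<\varepsilon\}}g\,A\nabla z\cdot\nabla z-\int(1-z/\varepsilon)_+A\nabla z\cdot\nabla g .$$
The first term on the right is nonnegative. The second tends to $0$ with $\varepsilon$, since $\nabla z=0$ a.e. on $\{z=0\}$. Hence $\nu\ge\mu$ on $\{z=0\}$. ∎

## 3. Two planar lemmas

Fix a smooth, radial, radially nonincreasing $\varphi\ge0$, supported in $B(0,1/2)\subset\mathbb R^2$, with integral 1. Write $\varphi_s=s^{-2}\varphi(\cdot/s)$. Fix also a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1/2]$ and $\chi=0$ on $[1,\infty)$.

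**Lemma 3 (weighted total curvature).** *Let $\Gamma$ be a positively oriented $C^2$ Jordan curve with signed curvature $\kappa$. If $0\le h\in L^\infty(\mathbb R^2)$, then*
$$\int_\Gamma (h*\varphi_s)\,\kappa\,d\mathcal H^1\ge-\frac{C\|h\|_\infty}{s}\,\mathcal H^1(\Gamma).$$

*Proof.* Let $\Delta$ be a disc whose boundary meets $\Gamma$ transversally, in $N$ points. We claim that
$$\int_{\Gamma\cap\Delta}\kappa\,d\mathcal H^1\ge-\pi N. \tag{3.1}$$
If $N=0$, the integral is $0$ or $2\pi$. Otherwise the intersection of $\Delta$ with the interior of $\Gamma$ is a nonempty finite union of Jordan domains, with $N$ corners in all. Their boundaries have total turning at least $2\pi$. The circular arcs contribute at most $2\pi$, and each corner at most $\pi$. This proves (3.1).

Fix $y$ and let $N(R)=\#(\Gamma\cap\partial B(y,R))$. By Sard's theorem, the intersection is transversal for a.e. $R$. With $\varphi_s'$ denoting the radial derivative, we have $\varphi_s(\cdot-y)=\int_0^\infty|\varphi_s'(R)|\mathbf 1_{B(y,R)}\,dR$. By (3.1) and the area formula,
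$$\int_\Gamma\varphi_s(x-y)\kappa(x)\,d\mathcal H^1(x)\ge-\pi\int_0^\infty|\varphi_s'(R)|N(R)\,dR\ge-\pi\int_\Gamma|\nabla\varphi_s(x-y)|\,d\mathcal H^1(x).$$
Multiply by $h(y)$ and integrate in $y$. ∎

For an elliptic $2\times2$ matrix $X$, put $c(X)=\big(\det\frac{X+X^T}2\big)^{1/2}$. We need a regularization of $A$ that has bounded variation in the scale parameter. We obtain one by updating the matrix only when its oscillation has halved.

**Lemma 4 (regularization).** *There are a smooth, uniformly elliptic matrix $M(x,s)$ on $\mathbb R^2\times(0,1/2)$ and a function $\beta:\mathbb R^2\times(0,\infty)\to[0,1]$ with the following properties. All constants depend only on $\Lambda$.*

1. *$|M(x,s)-A(x)|\le C\theta(x,3s)$ for a.e. $x$ and all $s$.*
2. *$s|\nabla_xM|+s|\partial_sM|\le C\beta(x,s)$.*
3. *$\int_0^\infty\beta(x,s)\,ds/s\le2$. Moreover $\beta(\cdot,s)$ is $C/s$-Lipschitz, and $\beta(x,s)\le2\beta(x,s')$ for $s\le s'\le2s$.*
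4. *$c(M(\cdot,s))=h_s*\varphi_s$ for some function $0\le h_s\le\Lambda$.*

*Proof.* The pair $\mathbf A=(A,c(A))$ takes values in the compact convex set
$$\mathcal K=\{X:X\text{ satisfies (1.1)}\}\times[\Lambda^{-1},\Lambda].$$
Its oscillation on $B(x,r)$ is at most $C\theta(x,r)$. For $m\ge0$, set
$$r_m(x)=\sup\{r\in(0,1]:\theta(x,r)\le2^{1-m}\Lambda\},\qquad\sup\emptyset=0 .$$
These functions are 1-Lipschitz, and $1=r_0\ge r_1\ge\cdots$.

Where $r_m(x)>0$, put $\mathbf A_m(x)=(\mathbf A*\varphi_{r_m(x)})(x)$. On that set,
$$|\nabla\mathbf A_m|\le C2^{-m}/r_m,\qquad|\mathbf A_m-\mathbf A_{m-1}|\le C2^{-m}\quad(m\ge1).$$
Define
$$\mathbf M(y,s)=\mathbf A_0(y)+\sum_{m\ge1}\big(\mathbf A_m(y)-\mathbf A_{m-1}(y)\big)\,\chi\big(s/r_m(y)\big),$$
where terms with $r_m(y)=0$ are zero. The partial sums are convex combinations of the $\mathbf A_m(y)$, so $\mathbf M$ takes values in $\mathcal K$. Put
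$$\beta(x,s)=\sum_{m\ge0}2^{-m}\frac{s\,r_m(x)}{(s+r_m(x))^2}.$$
Property 3 follows term by term.

Let $|y-x|\le s/2$. If $r_m(y)>s$, then $r_m(y)/2\le r_m(x)\le2r_m(y)$. Therefore
$$s|\nabla_{y,s}\mathbf M(y,s)|\le C\sum_{m:\,r_m(y)>s}2^{-m}\frac s{r_m(y)}\le C\beta(x,s). \tag{3.2}$$
Suppose also that $x$ is a Lebesgue point of $\mathbf A$. Whenever $r_m(y)\ge2s$, we have $|\mathbf M(y,s)-\mathbf A(x)|\le C2^{-m}$. This applies to every $m$ with $2^{1-m}\Lambda\ge\theta(y,2s)$. Hence
$$|\mathbf M(y,s)-\mathbf A(x)|\le C\theta(y,2s)\le C\theta(x,3s). \tag{3.3}$$

Finally, let $F(X,\gamma)=\gamma X/c(X)$ and
$$M(x,s)=F\Big(\int\mathbf M(x-sz,s)\varphi(z)\,dz\Big).$$
The map $F$ is smooth near $\mathcal K$, and $F(\mathbf A)=A$. The integral is the convolution $\mathbf M(\cdot,s)*\varphi_s$, which is smooth in $(x,s)$. Properties 1 and 2 follow from (3.3) and (3.2). Since $c(F(X,\gamma))=\gamma$, property 4 holds with $h_s$ equal to the last component of $\mathbf M(\cdot,s)$. ∎

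By properties 2 and 3, $M(x,\cdot)$ extends continuously to $s=0$ for every $x$.

## 4. Proof of Theorem A

The main point is that a nonnegative subsolution cannot vanish faster than linearly on a set charged by its Riesz measure.

**Proposition 5.** *Let $D=B(0,4)\subset\mathbb R^2$, let $E\subset\overline{B(0,1)}$ be compact, and put $d(x)=\operatorname{dist}(x,E)$. Suppose*
$$\Theta(s):=\sup_{\xi\in E}\int_0^s\theta(\xi,t)^2\,\frac{dt}t\longrightarrow0\qquad(s\to0). \tag{4.1}$$
*Let $u\in W^{1,2}(D)$ be a subsolution with $0\le u\le1$ and Riesz measure $\mu$. Suppose that $\operatorname{ess\,sup}_{B(\xi,s)}u=o(s)$ as $s\to0$, uniformly for $\xi\in E$. Then $\mu(E)=0$.*

*Proposition 5 implies Theorem A.* Take $u,\mu$ from (2.1). Suppose that $\mu(B(\xi,r))/r\to0$ on a subset of $\mathcal D$ of positive measure. By Egorov's theorem there is a compact set $E$ with $\mu(E)>0$ on which $u=0$, this convergence is uniform, and (4.1) holds.

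Lemma 1 gives the uniform $o(s)$ bound. Restrict $E$ to a small disc in which it still has positive measure, rescale, and normalize $u$. This contradicts Proposition 5.

The last assertion of Theorem A follows because the set where a finite measure has positive upper 1-density has $\sigma$-finite length [M, Theorem 6.9]. ∎

We now prove the proposition. Suppose $\mu(E)>0$. Choose a bounded modulus $\eta$ with $\eta(1)\ge1$ such that
$$u\le\psi(d)\quad\text{a.e. in }D,\qquad\text{where }\psi(s)=s\,\eta(s).$$
Concavity gives $\psi(3s/2)\le3\psi(s)$ for all $s$, and $\psi(s)\ge s^2$ for $s\le1$.

There will be three small parameters, chosen in the order $\tau,\delta,r$. Constants $C$ are independent of all three. Constants $C_\tau$ may depend on $\tau$, but not on $\delta$ or $r$.

### Step 1. Spreading the measure

Let $0<r<1$ and $\rho=d+r$. For a large constant $K=K(\Lambda)$, let $v\in1+W_0^{1,2}(D)$ solve
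$$\operatorname{div}(A\nabla v)=K\rho^{-2}(v-\psi(\rho))_+ .$$
The solution exists because the corresponding operator is Lipschitz and strongly monotone. It is Hölder continuous on $\overline D$, and $v\le1$. The right side vanishes where $v<u$, so testing with $(u-v)_+$ gives $v\ge u$.

Write the equation as
$$\operatorname{div}(A\nabla v)=Vv,\qquad V=K\rho^{-2}\big(1-\psi(\rho)/v\big)_+,\qquad d\nu=Vv\,dx.$$
The potential $V$ is Hölder continuous and $0\le V\le K\rho^{-2}$. Harnack's inequality gives $v>0$. Also
$$\{V>0\}=\{v>\psi(\rho)\}\subset\{\rho<1\}\subset B(0,2).$$

We claim that
$$v\le6\psi(\rho). \tag{4.2}$$
Let $L=\max v/\psi(\rho)$ be attained at $x_0$, and assume $L>3$. Then $\rho_0=\rho(x_0)<1$. Put $\psi_0=\psi(\rho_0)$.

On $B(x_0,\rho_0/2)$, the subsolution $z=(v-3\psi_0)_+$ satisfies $z\le3L\psi_0$ and $z\le(v-\psi(\rho))_+$. Testing the equation with $zg^2$, for a cutoff $g$ supported in this ball, gives
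$$K\rho_0^{-2}\int z^2g^2\le C\int z^2|\nabla g|^2.$$
Local boundedness of subsolutions now gives $(L-3)\psi_0=z(x_0)\le CK^{-1/2}L\psi_0$, with $C=C(\Lambda)$. Fix $K$ with $CK^{-1/2}\le1/2$. Then $L\le6$, which proves (4.2).

Next we claim that
$$\text{for every }\delta>0\text{ there is }r<\delta\text{ with }\ \nu(\{d<\delta\})\ge\mu(E)/2. \tag{4.3}$$
Since $\nu$ is supported in $\overline{B(0,2)}$, Caccioppoli's inequality gives $\nu(D)\le C$. Testing with $1-v$ then gives $\|\nabla v\|_2\le C$.

Along a sequence $r\to0$, the functions $v$ therefore converge weakly to a subsolution $v_0$, and the measures $\nu$ converge weakly to its Riesz measure $\nu_0$. We have $u\le v_0\le6\psi(d)$, so $u=v_0=0$ on $E$. Lemma 2 gives $\nu_0(E)\ge\mu(E)$. Since $\{d<\delta\}$ is open, (4.3) follows.

### Step 2. A quasilinear replacement

Take $\tau>0$ with $(4\tau)^{1/8}<1/2$. For $0\le t\le1$, set
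$$\mathcal A(x,t)=\chi(t/2\tau)\,M(x,t^{1/8})+\big(1-\chi(t/2\tau)\big)A(x).$$
There is a function $w\in(1+W_0^{1,2}(D))\cap C(\overline D)$ with $0<w\le1$ and
$$\operatorname{div}(\tilde A\nabla w)=Vw,\qquad\tilde A(x)=\mathcal A(x,w(x)). \tag{4.4}$$
To see this, send each $z\in C(\overline D)$ with $0\le z\le1$ to the solution of the linear problem with matrix $\mathcal A(x,z(x))$. The solutions take values in $[0,1]$ and are uniformly Hölder continuous on $\overline D$. The map is continuous because $\mathcal A$ is bounded and continuous in $t$. Schauder's fixed point theorem applies, and positivity follows from Harnack's inequality.

On the relatively compact open set $\{w<\tau\}$ we have $\tilde A=M(x,w^{1/8})$. Two applications of Schauder regularity show that $w$ is $C^2$ there.

Put $d\tilde\nu=Vw\,dx$. As before, $\tilde\nu(D)\le C$. For $0<t\le1$, testing (4.4) with $(t-w)_+$ gives
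$$\int_{\{w<t\}}|\nabla w|^2\le Ct,\qquad\text{and hence}\qquad\int_Dw^{-1/2}|\nabla w|^2\le C. \tag{4.5}$$
Now test with $(t-w)_+g$, where $g\ge0$ is Lipschitz, and use (4.5). This gives
$$\frac1t\int_{\{w<t\}}g|\nabla w|^2\le C\int_{\{w<t\}}g\,d\tilde\nu+Ct^{1/2}\operatorname{Lip}(g). \tag{4.6}$$

We need two consequences of (4.6). The first is
$$\int_{\{w<\tau\}}\beta(x,w^{1/8})\frac{|\nabla w|^2}w\le C. \tag{4.7}$$
Indeed, $1/w=2\int_w^{2w}t^{-2}dt$. By Lemma 4(3) and (4.6), the left side is at most
$$4\int_0^{2\tau}\frac{dt}{t^2}\int_{\{w<t\}}\beta(x,t^{1/8})|\nabla w|^2
\le C\int_D\int_0^{2\tau}\beta(x,t^{1/8})\frac{dt}t\,d\tilde\nu+C\int_0^{2\tau}t^{3/8}\frac{dt}t\le C.$$

The second is
$$\int_D|A-\tilde A|^2\frac{|\nabla w|^2}w\le C\,\Theta\big(8(4\tau)^{1/8}\big)+C\tau^{3/8}. \tag{4.8}$$
To prove it, let $t\le4\tau$ and $s=t^{1/8}$, and define the $C/s$-Lipschitz function
$$g_t(x)=\sup_{\xi\in E}\,\theta(\xi,4s)^2\Big(2-\frac{|x-\xi|}s\Big)_++\min\Big\{1,\Big(\frac{2d(x)}s-1\Big)_+\Big\}.$$
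Then $|A-\tilde A|^2\le Cg_t$ a.e. on $\{w<t\}$. Where $d\le s$ this follows from Lemma 4(1), and elsewhere $g_t\ge1$.

The first summand of $g_t(x)$ is at most $2\theta(\xi_x,8s)^2$, where $\xi_x\in E$ is a nearest point to $x$. The second summand vanishes unless $d>s/2$. On $\{d>s/2,\ w<t\}$ we have $Vw\le Cts^{-2}=Ct^{3/4}$.

Since $\tilde A=A$ on $\{w\ge2\tau\}$, the left side of (4.8) is at most
$$2\int_0^{4\tau}\frac{dt}{t^2}\int_{\{w<t\}}g_t|\nabla w|^2\le C\,\Theta\big(8(4\tau)^{1/8}\big)\,\tilde\nu(D)+C\int_0^{4\tau}\big(t^{3/4}+t^{3/8}\big)\frac{dt}t .$$
This proves (4.8).

### Step 3. The replacement has small relative entropy

Let $f=\log(w/v)$, a bounded function in $W_0^{1,2}(D)$. Test (4.4) with $f$, and test the equation for $v$ with $e^f-1$. Since $e^f\nabla v=\nabla w-w\nabla f$, we get
$$\int\tilde A\nabla w\cdot\nabla f+\int fe^f\,d\nu=0,$$
$$\int A\nabla w\cdot\nabla f-\int wA\nabla f\cdot\nabla f+\int(e^f-1)\,d\nu=0.$$
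Subtracting,
$$\int(fe^f-e^f+1)\,d\nu+\int wA\nabla f\cdot\nabla f=\int(A-\tilde A)\nabla w\cdot\nabla f .$$
By Young's inequality,
$$\int(fe^f-e^f+1)\,d\nu\le\frac\Lambda4\int|A-\tilde A|^2\frac{|\nabla w|^2}w.$$

Using (4.1) and (4.8), **we now fix $\tau$** so small that the right side is at most $\mu(E)/40$ for every $r$. The integrand on the left is nonnegative, and it exceeds $1/10$ when $|f|>\log2$. Since $d\tilde\nu=e^fd\nu$, we obtain
$$\nu(\{|f|>\log2\})\le\mu(E)/4,\qquad\int f_+\,d\tilde\nu\le C. \tag{4.9}$$

### Step 4. A gradient bound

Suppose $V(x)>0$, and write $\rho=\rho(x)$. On $B(x,\rho/2)$ we have $V\le4K\rho^{-2}$. Harnack's inequality gives a constant $C_1=C_1(\Lambda)\ge1$ with
$$C_1^{-1}w(x)\le w\le C_1w(x)\quad\text{on }B(x,\rho/4).$$
Put $\tau'=\tau/(2C_1)$. We claim that
$$|\nabla w(x)|\le C\,\frac{w(x)}{\rho(x)}\qquad\text{if }V(x)>0\text{ and }\rho(x)^8\le w(x)\le\tau'. \tag{4.10}$$

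On $B(0,1/4)$, the function $z(y)=w(x+\rho y)/w(x)$ takes values in $[C_1^{-1},C_1]$. It solves a divergence form equation with right side bounded by $C$ and with matrix
$$M\big(x+\rho y,\ (w(x)z)^{1/8}\big).$$
By Lemma 4(2) and $\rho\le w(x)^{1/8}$, this matrix is a $C$-Lipschitz function of $(y,z)$. The De Giorgi estimate bounds a Hölder norm of $z$ on $B(0,1/8)$, and hence a Hölder norm of the matrix. The interior $C^{1,\alpha}$ estimate then gives $|\nabla z(0)|\le C$, which is (4.10).

### Step 5. The logarithmic integral

Put $\zeta(t)=\chi(t/\tau')$. We prove
$$\int\zeta(w)\log\frac1{|\nabla w|}\,d\tilde\nu\le C_\tau. \tag{4.11}$$

We work in $\{w<\tau\}$. Let $J$ be rotation by $\pi/2$, and write
$$\tilde A=S+bJ\ \ (S\text{ symmetric}),\qquad p=\nabla w,\qquad H=D^2w,\qquad q=Sp\cdot p\approx|p|^2 .$$
All errors will be bounded by a multiple of
$$\mathcal E=w^{-1/8}\big(|p|^{1/2}+|p|^2\big)+\beta(x,w^{1/8})\frac{|p|^2}w .$$
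Since $w^{-1/8}|p|^{1/2}\le1+w^{-1/2}|p|^2$, estimates (4.5) and (4.7) give $\int_{\{w<\tau\}}\mathcal E\le C$.

Lemma 4(2) gives $|\nabla S||p|\le C\mathcal E$. Also $\operatorname{div}(bJp)=\nabla b\cdot Jp$. The part of $\nabla b$ that comes from the dependence on $w$ is parallel to $p$, so it does not contribute. Thus
$$\operatorname{div}(Sp)=Vw+O(w^{-1/8}|p|),\qquad\operatorname{tr}(SH)=Vw+O(\mathcal E). \tag{4.12}$$

Where $p\ne0$, set
$$\mathbf n=\frac p{|p|},\qquad\kappa=\operatorname{div}\mathbf n=\frac{HJp\cdot Jp}{|p|^3},\qquad G=\frac{\det S}{S\mathbf n\cdot\mathbf n}.$$
We interpret $G\kappa|p|$ as $0$ where $p=0$. In two dimensions,
$$qS-Sp\otimes Sp=(\det S)\,Jp\otimes Jp,$$
as one checks in coordinates in which $S$ is diagonal. Consequently
$$HSp\cdot Sp=q\big(\operatorname{tr}(SH)-G\kappa|p|\big). \tag{4.13}$$

For $0<\varepsilon<1$, put $\ell=\frac12\log(q+\varepsilon)$. Then $|p||\ell|\le C(|p|^{1/2}+|p|^2)$, and
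$$Sp\cdot\nabla\ell=\frac{HSp\cdot Sp}{q+\varepsilon}+O(\mathcal E).$$
With (4.12) and (4.13), this gives
$$\operatorname{div}(\ell\,Sp)=\ell\,Vw+\frac q{q+\varepsilon}\big(Vw-G\kappa|p|\big)+O(\mathcal E).$$
Multiply by $\zeta(w)$, which has compact support in $\{w<\tau\}$, and integrate by parts:
$$-\int\zeta(w)\,\ell\,d\tilde\nu\le\int\zeta'(w)\,q\ell+\tilde\nu(D)-\int\zeta(w)\frac q{q+\varepsilon}\,G\kappa|p|+C.$$
Since $\zeta'\le0$ and $q\ell\ge-1$, the first term on the right is at most $C_\tau$.

Let $\varepsilon\to0$. We use monotone convergence on the left. On the right we use dominated convergence, which applies because $|\kappa||p|\le|H|$. The coarea formula then yields
$$\int\zeta(w)\log\frac1{|p|}\,d\tilde\nu\le C_\tau-\int_0^{\tau'}\zeta(t)\int_{\{w=t\}}G\kappa\,d\mathcal H^1\,dt. \tag{4.14}$$

By Sard's theorem, for a.e. $t\in(0,\tau')$ the set $\{w=t\}$ is a finite union of $C^2$ Jordan curves on which $p\ne0$. Let $\Gamma$ be one of them. The function $w$ is a subsolution in the whole disc $D$, so $w\le t$ inside $\Gamma$. Therefore $\mathbf n$ is the outer normal of $\Gamma$, and $\kappa$ is its curvature for the positive orientation.

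Write $\mathbf n=e_\alpha:=(\cos\alpha,\sin\alpha)$, so that $\kappa$ is the arclength derivative of $\alpha$. For a fixed elliptic matrix $X$, the mean of $c(X)^2/(Xe_\alpha\cdot e_\alpha)$ over $\alpha$ is $c(X)$. Hence
$$\frac{c(X)^2}{Xe_\alpha\cdot e_\alpha}=c(X)+\partial_\alpha U(X,\alpha),$$
with $U$ smooth and $2\pi$-periodic in $\alpha$.

On $\Gamma$ we have $\tilde A=M(\cdot,t^{1/8})$, whose tangential derivative is $O(t^{-1/8})$. The tangential derivative of $U(\tilde A,\alpha)$ has integral zero over $\Gamma$. Thus
$$\int_\Gamma G\kappa\,d\mathcal H^1\ge\int_\Gamma c\big(M(\cdot,t^{1/8})\big)\,\kappa\,d\mathcal H^1-Ct^{-1/8}\mathcal H^1(\Gamma)\ge-Ct^{-1/8}\mathcal H^1(\Gamma).$$
The last inequality uses Lemma 4(4) and Lemma 3.

Sum over the curves and apply the coarea formula again. The right side of (4.14) is at most $C_\tau+C\int w^{-1/8}|p|$, which is at most $C_\tau$ by (4.5). This proves (4.11).

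### Step 6. Conclusion

Let $Y=\{V>0,\ w\ge\rho^8\}$. Outside $Y$ we have $Vw\le K$. Hence
$$\int_{D\setminus Y}\zeta(w)\log\frac1{|\nabla w|}\,d\tilde\nu\ge-K\int_D|\nabla w|\ge-C.$$
On $Y\cap\{\zeta(w)\ne0\}$, estimates (4.10) and (4.2) give $|\nabla w|\le Ce^f\eta(\rho)$. Combining these facts with (4.9) and (4.11), we obtain
$$\int_Y\zeta(w)\log\frac{\|\eta\|_\infty}{\eta(\rho)}\,d\tilde\nu\le C_\tau. \tag{4.15}$$
The integrand is nonnegative.

Take $\delta<1/4$ with $12\psi(2\delta)\le\tau'/2$, and choose $r<\delta$ as in (4.3). Let
$$Z=\{d<\delta,\ V>0,\ |f|\le\log2\}.$$
By (4.3) and (4.9), $\nu(Z)\ge\mu(E)/4$, so $\tilde\nu(Z)\ge\mu(E)/8$. On $Z$ we have $\rho<2\delta$ and
$$\rho^8\le\tfrac12\psi(\rho)\le w\le12\psi(\rho)\le\tau'/2 .$$
Thus $Z\subset Y$ and $\zeta(w)=1$ on $Z$. Now (4.15) gives
$$\frac{\mu(E)}8\,\log\frac{\|\eta\|_\infty}{\eta(2\delta)}\le C_\tau .$$
This is false for small $\delta$. Proposition 5 and Theorem A are proved. ∎

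## 5. Proof of Theorem B

Identify $\mathbb R^2$ with $\mathbb C$. We construct a quasiconformal map whose dilatation has modulus of continuity $\vartheta$ and whose difference quotients along the real line tend to infinity almost everywhere. Constants $C$ may depend on $\vartheta$, but not on the small number $c_0>0$.

### A Riesz product

For $j\ge1$, put $\varepsilon_j=c_0\vartheta(16^{-j})\le1$. Then $\sum\varepsilon_j^2=\infty$. Concavity gives $\vartheta(16^{-j})\le(1+4^k16^{-j})\vartheta(4^{-k})$, and hence
$$\sum_{j\le k}4^{j-k}\varepsilon_j\le2c_0\vartheta(4^{-k}). \tag{5.1}$$
Define
$$P_0=1,\qquad P_k(x)=\prod_{j=1}^k\big(1+i\varepsilon_j\cos4^jx\big).$$
The sequence $|P_k(x)|$ is nondecreasing, and
$$|P_k(x)|\to\infty\quad\text{for a.e. }x. \tag{5.2}$$
Indeed, $\sum_{j\le k}\varepsilon_j^2\cos^24^jx$ has mean $\frac12\sum_{j\le k}\varepsilon_j^2$ and variance at most $\sum_{j\le k}\varepsilon_j^2$. By Chebyshev's inequality and monotonicity, it tends to infinity a.e.

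We also have $\big|\log|P_k(x')|-\log|P_k(x)|\big|\le\sum_{j\le k}\min(1,4^j|x-x'|)$. Therefore
$$|P_k(x')|\le C(1+4^k|x-x'|)\,|P_k(x)|. \tag{5.3}$$

The frequencies of $P_j-P_{j-1}$ have absolute value in $[\frac234^j,\frac434^j]$. Let $T_j$ be its periodic primitive with mean zero. Then $T_j^{(m)}$ equals $4^{j(m-1)}$ times the convolution of $P_j-P_{j-1}$ with $4^jK_m(4^j\cdot)$, for a fixed Schwartz function $K_m$. By (5.3),
$$|T_j^{(m)}(x)|\le C\varepsilon_j4^{j(m-1)}|P_{j-1}(x)|,\qquad0\le m\le3. \tag{5.4}$$

### The map

Take $\chi_0\in C_c^\infty(-4,4)$ equal to 1 on $[-1,1]$, and set
$$\Phi(x+iy)=x+iy+\sum_{j\ge1}\chi_0(4^jy)\big(T_j(x)+iyT_j'(x)\big).$$
The series converges uniformly, because $|P_j|\le2^j$. We have $\Phi(z+2\pi)=\Phi(z)+2\pi$, and $\Phi(z)=z$ for $|y|\ge1$.

Suppose $4^{-k}\le|y|<4^{1-k}$. The cutoffs equal 1 for $j<k$ and vanish for $j>k$. Differentiating and using (5.1) and (5.4), we get
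$$|\Phi_x-P_{k-1}(x)|+|\Phi_y-iP_{k-1}(x)|+|y||D^2\Phi|\le Cc_0\vartheta(|y|)\,|P_{k-1}(x)|. \tag{5.5}$$
For small $c_0$, the Jacobian is therefore positive, and both singular values of $D\Phi$ lie between $|P_{k-1}|/2$ and $2|P_{k-1}|$.

The same estimates hold for the partial sums, which correspond to setting $\varepsilon_j=0$ for large $j$. Each partial sum is thus a proper local diffeomorphism of $\mathbb C$, hence a diffeomorphism. It is 4-quasiconformal and has a 2-Lipschitz inverse. The limit $\Phi$ is then a quasiconformal homeomorphism with a 2-Lipschitz inverse.

Let $Q=D\Phi\,D\Phi^T/\det D\Phi$ off the real line, and $Q=I$ on it. By (5.5),
$$|Q-I|\le Cc_0\vartheta(|y|),\qquad|\nabla Q|\le Cc_0\vartheta(|y|)/|y|.$$
It follows that $|Q(z)-Q(z')|\le Cc_0\vartheta(|z-z'|)$. For $|z-z'|\ge|y|/2$ use the first bound. Otherwise use the second, and the fact that $\vartheta(t)/t$ is nonincreasing.

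Define a quasiconformal map $\Psi$ of $\mathbb C$ by $\Psi(e^{iz})=e^{i\Phi(z)}$ and $\Psi(0)=0$. Put
$$\Omega=\Psi(\mathbb D),\qquad A=\frac{D\Psi\,D\Psi^T}{\det D\Psi}\circ\Psi^{-1}.$$
The matrix $A$ is symmetric and uniformly elliptic, with determinant 1. It equals $I$ outside the annulus $e^{-1}\le|\xi|\le e$.

At $\xi=e^{i\Phi(z)}$, the matrix $A(\xi)-I$ is $Q(z)-I$ conjugated by the rotation through $\arg(i\xi)$. Since $\Phi^{-1}$ is Lipschitz, $A$ has modulus of continuity $Cc_0\vartheta$. We take $Cc_0\le1$.

The solutions of $\operatorname{div}(A\nabla\,\cdot)=0$ in $\Omega$ are the functions $h\circ\Psi^{-1}$ with $h$ harmonic in $\mathbb D$. Hence $\omega=\omega^0_{\Omega,A}$ is the image under $\Psi$ of normalized arclength on $\partial\mathbb D$.

### The density vanishes

Let $x,x'$ be real with $4^{-k-1}<|x-x'|\le4^{-k}$. Then
$$\Phi(x')-\Phi(x)=\int_x^{x'}P_k+\sum_{j>k}\big(T_j(x')-T_j(x)\big).$$
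By (5.1), $|P_k'/P_k|\le Cc_04^k$. So $P_k=(1+O(c_0))P_k(x)$ between $x$ and $x'$. By (5.4) and $|P_j|\le2^{j-k}|P_k|$, the sum is $O(c_04^{-k}|P_k(x)|)$. For small $c_0$ we conclude that
$$|\Phi(x')-\Phi(x)|\ge\tfrac12|P_k(x)|\,|x-x'|.$$

Together with (5.2), this gives $\omega(B(\xi,r))=o(r)$ for $\omega$-a.e. $\xi$. By [M, Theorem 6.9], $\omega$ vanishes on every set of finite length, and hence on every set of $\sigma$-finite length. ∎

## 6. Proof of Theorem C

Take $u$ and the probability measure $\mu$ from (2.1). The set where
$$\liminf_{r\to0}\frac{\log\mu(B(\xi,r))}{\log r}\le d_n$$
has Hausdorff dimension at most $d_n$, by the Vitali covering lemma. It suffices to show that this set contains $\mu$-a.e. point of $\mathcal V$.

Suppose it does not. Then there are numbers $s>\sigma>d_n\ge n-1$ and a compact set $E\subset\mathcal V\cap\operatorname{supp}\mu$, with $\mu(E)>0$, such that:

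* $u=0$ on $E$;
* the mean oscillation of $A$ on $B(\xi,r)$ tends to $0$ uniformly for $\xi\in E$;
* there is $j_0$ with $\mu(B(\xi,2^{-j}))\le2^{-js}$ for all $\xi\in E$ and $j\ge j_0$.

We will produce a domain whose harmonic measure has dimension at least $\sigma$.

### Selection of scales

For $\xi\in E$, put
$$a_j(\xi)=-\log_2\mu(B(\xi,2^{-j})),\qquad m_j(\xi)=\min_{k\ge j}\big(a_k(\xi)-\sigma k\big).$$
Let $E_j=\{\xi\in E:m_j(\xi)=a_j(\xi)-\sigma j\}$. With $R=2^{-j}$, the definition gives
$$\mu(B(\xi,t))\le C(t/R)^\sigma\mu(B(\xi,R))\qquad(\xi\in E_j,\ 0<t\le R). \tag{6.1}$$

Off $E_j$ we have $m_{j+1}=m_j$, and on $E_j$ we have $m_{j+1}-m_j\le a_{j+1}-a_j$. Also $m_0\le a_0\le C$ on $E$, while $m_N\ge(s-\sigma)N$ for $N\ge j_0$. Therefore
$$(s-\sigma)N-C\le\sum_{j<N}\mathbf 1_{E_j}\,(a_{j+1}-a_j)\quad\text{on }E. \tag{6.2}$$

Partition $\mathbb R^n$ into congruent cubes $I$ of diameter $2^{-j-2}$. Then
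$$\int_E2^{a_{j+1}-a_j}\,d\mu\le\sum_{\mu(I)>0}\mu(I)\,\frac{\mu(C_nI)}{\mu(I)}\le C.$$
In particular $\int_E(a_{j+1}-a_j)^2\,d\mu\le C$. Integrate (6.2) and apply the Cauchy–Schwarz inequality. It follows that there is $c>0$ with
$$\mu(E_j)\ge c\quad\text{for infinitely many }j.$$

### Blow-up

For such a $j$, let $R=2^{-j}$ and $r=R/32$. Take a maximal $r$-separated subset of $E_j$. The closed balls of radius $r$ about its points cover $E_j$, and the balls of radius $2R$ have bounded overlap. So one of its points $\xi_j$ satisfies
$$\mu\big(E_j\cap\overline{B(\xi_j,r)}\big)\ge c'L_j,\qquad L_j:=\mu(B(\xi_j,2R)),$$
with $c'>0$ independent of $j$. Define
$$u_j(y)=\frac{r^{n-2}u(\xi_j+ry)}{L_j},\qquad\mu_j(X)=\frac{\mu(\xi_j+rX)}{L_j},\qquad A_j(y)=A(\xi_j+ry),$$
and $F_j=\{y:|y|\le1,\ \xi_j+ry\in E_j\}$.

For large $j$ we have $\operatorname{div}(A_j\nabla u_j)=\mu_j$ in $B(0,4)$, and $\mu_j(F_j)\ge c'$. By (6.1) and Lemma 1,
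$$\mu_j(B(y,t))\le Ct^\sigma,\qquad\operatorname*{ess\,sup}_{B(y,t)}u_j\le Ct^{\sigma-n+2}\qquad(y\in F_j,\ 0<t\le4). \tag{6.3}$$
Since $0\in F_j$, the $u_j$ are uniformly bounded on $B(0,4)$. By Caccioppoli's inequality they are bounded in $W^{1,2}(B(0,3))$.

Pass to a subsequence along which the following hold in $B(0,3)$:

* $u_j\to u_\infty$ weakly in $W^{1,2}$, and $\mu_j\to\mu_\infty$ weakly;
* $A_j$ converges in $L^2$ to a constant elliptic matrix $A_\infty$;
* $\overline{F_j}$ converges in the Hausdorff metric to a compact set $F\subset\overline{B(0,1)}$.

Then $\operatorname{div}(A_\infty\nabla u_\infty)=\mu_\infty$ and $\mu_\infty(F)\ge c'$. The bounds (6.3) hold for $u_\infty$ and $\mu_\infty$ at every $y\in F$, for $t\le1$.

### Comparison with harmonic measure

The constant antisymmetric part of $A_\infty$ does not affect the equation. After a linear change of variables, we may therefore assume that $u_\infty$ is bounded, nonnegative and subharmonic near the closure of an open ellipsoid $O\supset F$. By (6.3), it tends to $0$ at every point of $F$.

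Choose a ball $O'\supset\overline O$. Let $\Omega'$ be the component of $O'\setminus F$ that contains $O'\setminus O$. Apply the construction (2.1) to the Laplacian in $\Omega'$, with source supported in $O'\setminus\overline O$. This gives a function $u'$ and a measure $\mu'$ comparable to the harmonic measure of $\Omega'$.

The function $u'\ge0$ is harmonic in $O\setminus F$, and it is continuous and positive near $\partial O$. The maximum principle gives $u_\infty\le Cu'$ in $O$. Both functions vanish q.e. on $F$, so Lemma 2 gives
$$\mu_\infty|_F\le C\mu'.$$

By (6.3), the nonzero measure $\mu_\infty|_F$ vanishes on every set of dimension less than $\sigma$. No such set can therefore carry the harmonic measure of $\Omega'$. Thus $d_n\ge\sigma$, a contradiction. ∎
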